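# The Dirichlet problem for nondivergence form elliptic operators with transversally independent coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L=\sum A_{ij}\partial_i\partial_j$ be uniformly elliptic in the domain above a Lipschitz graph, with measurable coefficients independent of the vertical variable. We prove, in every dimension, that its harmonic measure is in $A_\infty$ with respect to surface measure. Consequently the $L^p$ Dirichlet problem is solvable for all large $p$. No regularity or smallness is assumed, and no $A_2$ condition is placed on the adjoint solution. The result follows from an estimate that requires no structure of the coefficients. That estimate also shows that, for arbitrary continuous coefficients, surface measure is absolutely continuous with respect to harmonic measure on almost every vertical translate of the domain.

## 1. Introduction

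Let $N=n+1\ge2$, and write $X=(x,t)\in\mathbb R^n\times\mathbb R$. We consider

$$
Lu=A:D^2u=\sum_{i,j=1}^NA_{ij}\partial_i\partial_ju,\qquad A=A^T\text{ real},\qquad \lambda|\xi|^2\le A\xi\cdot\xi\le\lambda^{-1}|\xi|^2, \tag{1.1}
$$

in $\Omega=\{t>\psi(x)\}$, where $\psi$ is $K$-Lipschitz. Put $\delta(X)=t-\psi(x)$. We identify $\partial\Omega$ with $\mathbb R^n$, so that surface measure is comparable to Lebesgue measure. For a cube $Q\subset\mathbb R^n$ with centre $x_Q$ and side $\ell(Q)$, set

$$
T(Q)=\{x\in\operatorname{int}Q,\ 0<\delta<\ell(Q)\},\qquad X_Q=(x_Q,\psi(x_Q)+3\ell(Q)).
$$

The nontangential maximal function is $N_*u(x_0)=\sup\{|u(X)|:|x-x_0|<\delta(X)\}$.

For continuous $A$, harmonic measure $\omega^X$ is the probability measure representing bounded solutions of the continuous Dirichlet problem. For general measurable coefficients uniqueness can fail [Na], so one uses approximation. If $A=A(x)$ is measurable, *a harmonic measure of $L$* means any family of weak limits $\omega^X=\lim_j\omega_j^X$, $X\in\Omega$. Here $\omega_j$ belongs to smooth matrices $A_j(x)$ that satisfy (1.1) and converge to $A$ almost everywhere. Such families exist and represent every bounded strong solution that is continuous up to the boundary (Section 2).

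### Previous results

For the Laplacian, the $A_\infty$ property is Dahlberg's theorem [Da]. For *divergence form* operators with real $t$-independent coefficients it was proved:

- by Jerison and Kenig [JK] for symmetric matrices;
- by Kenig, Koch, Pipher and Toro [KKPT] for nonsymmetric matrices when $n=1$;
- by Hofmann, Kenig, Mayboroda and Pipher [HKMP] in all dimensions;
- by Hofmann, Le and Morris [HLM] when the ellipticity degenerates like an $A_2$ weight.

Much less is known in nondivergence form. Modica, Mortola and Salsa [MMS] showed that harmonic measure can be singular for continuous coefficients. Positive results are due to Rios [R1, R2], Dindoš, Petermichl and Pipher [DPP], and Dindoš and Wall [DW]. They require a Carleson condition, either on the oscillation of $A$ in *all* directions or on its distance from an operator already known to be good.

If $A=A(x)$ and $n=1$, dividing by $A_{11}$ puts $L$ in divergence form, and [KKPT] applies. For $n\ge2$ there is no such reduction in general. Escauriaza, Hidalgo-Palencia and Hofmann [EHH] began the study of the Kato square root problem in nondivergence form, with boundary value problems as the stated eventual goal. They solved it when the positive adjoint solution is an $A_2$ weight, a hypothesis that can fail. To my knowledge, the nondivergence form of the theorems of [JK, HKMP] has remained open for $n\ge2$, even for continuous coefficients in a half-space.

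### New results

We write $\langle f\rangle_E$ for the Lebesgue average of $f$ over $E$.

**Theorem A.** *There are $q>1$ and $C$, depending only on $n,\lambda,K$, with the following property. Let $A=A(x)$ be measurable and satisfy (1.1), and let $\omega$ be any harmonic measure of $L$ in $\Omega$. Then $\omega^X$ and Lebesgue measure are mutually absolutely continuous, and $k^X=d\omega^X/dx$ satisfies*

$$
\langle (k^X)^q\rangle_Q^{1/q}\le C\langle k^X\rangle_Q\qquad\text{for all cubes }Q\text{ and all }X\in\Omega\setminus T(2Q). \tag{1.2}
$$

*Let $q'=q/(q-1)<p<\infty$ and $f\in L^p(\mathbb R^n)$. Then $u(X)=\int f\,d\omega^X$ converges nontangentially to $f$ almost everywhere, and*

$$
\|N_*u\|_{L^p}\le C(n,\lambda,K,p)\|f\|_{L^p}.
$$

The exponent $q$ cannot be chosen independently of $\lambda$ (Section 8). Theorem A is deduced from the following result, in which the coefficients may depend on all variables.

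**Theorem B.** *Let $A=A(x,t)$ be continuous on $\mathbb R^N$ and satisfy (1.1). Fix a cube $R\subset\mathbb R^n$. Let $\omega_h$ be the harmonic measure of $\Omega_h=\Omega+he_N$ with pole $X_R+he_N$. There is a measurable function $m\ge0$ with*

$$
\frac1{\ell(R)}\int_0^{\ell(R)}m(h)\,dh\le C(n,\lambda,K)
$$

*such that, for $0<h<\ell(R)$ and every Borel set $E\subset R$ with $|E|>0$,*

$$
\omega_h(E)\ge\exp\big(-m(h)|R|/|E|\big). \tag{1.3}
$$

*In particular, for almost every $h\in\mathbb R$, surface measure on $\partial\Omega_h$ is absolutely continuous with respect to harmonic measure.*

Thus, for a fixed operator, harmonic measure can be singular only on a null set of translates.

### Method

We use the scheme of [HLM]. There, a weighted Carleson measure estimate for bounded solutions is proved by splitting coefficient vector fields into a divergence-free part and terms controlled by square functions. The $A_\infty$ property is then deduced directly, following [KKiPT].

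To bring $L$ into this setting, take a positive solution of $L^*w=0$ and put $M=wA$. Then

$$
wLu=\operatorname{div}(M\nabla u)-\operatorname{div}M\cdot\nabla u,\qquad \operatorname{div}\operatorname{div}M=0. \tag{1.4}
$$

The matrix $M$ is degenerate elliptic with weight $w$. Square functions with this weight were studied in [EK].

However, $w$ is only an $A_\infty$ weight, and the drift in (1.4) has no uniform pointwise bound. The Poincaré and Kato estimates used in [HLM] are therefore unavailable. Unweighted gradient estimates cannot replace them, since even the interior $W^{1,1}$ estimate fails for $N\ge3$ [U].

Instead we prove a weighted Poincaré inequality *for solutions*. Combined with Lin's $W^{2,\varepsilon}$ estimate, it shows that the martingale differences of $\nabla u$ decay geometrically in $L^2(w)$. We pair these with the martingale differences of $M$, which satisfy a packing condition because $w\in A_\infty$.

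## 2. Preliminaries

Implicit constants depend only on $n,\lambda,K$. Cubes are half-open and parallel to the axes. For a cube $J$, let $\mathcal D_k(J)$ be the family obtained by bisecting $J$ $k$ times, and let $\mathcal D(J)=\bigcup_{k\ge0}\mathcal D_k(J)$. The divergence of a matrix is taken row by row.

**Unless otherwise stated, $A$ is smooth on $\mathbb R^N$ and may depend on all variables.** No constant depends on its smoothness. We use the following known results.

**(F1) Krylov–Safonov estimates** (see [CC]). Nonnegative solutions satisfy Harnack's inequality. There is $\kappa\in(0,1)$ such that solutions in a ball $B$ satisfy $\operatorname{osc}_{\rho B}u\lesssim\rho^\kappa\operatorname{osc}_Bu$ for $0<\rho<1$. If $Lu=0$ in $T(2Q)$ and $\limsup u\le0$ on $\operatorname{int}2Q$, then

$$
u\lesssim(\delta/\ell(Q))^\kappa\sup_{T(2Q)}u_+\quad\text{in }T(Q).
$$

The underlying growth lemma, applied in large balls, gives the maximum principle for bounded solutions in any open subset of $\Omega$. For a Borel set $F$, the function $\omega^X(F)$ is a solution that vanishes continuously on $\mathbb R^n\setminus\overline F$.

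**(F2) Boundary Harnack inequality** [FGMS; DS, Theorem 1.1]. If $v_1,v_2$ are positive solutions in $\Omega$ that vanish continuously on $\operatorname{int}2Q$, then $v_1/v_2\approx v_1(X_Q)/v_2(X_Q)$ in $T(Q)$.

**(F3) The adjoint solution** [E, FS]. There is a smooth $w>0$ on $\mathbb R^N$ with $\sum\partial_i\partial_j(wA_{ij})=0$. It is doubling and satisfies a reverse Hölder inequality with exponent $N/(N-1)$, with constants depending only on $N,\lambda$. Hence [CF] there is $\theta>0$ such that, for every ball or cube $B$ and measurable $E\subset B$,

$$
(|E|/|B|)^{1/\theta}\lesssim w(E)/w(B)\lesssim(|E|/|B|)^\theta. \tag{2.1}
$$

Here $w(E)=\int_Ew$. We fix $w$, put $M=wA$, and write $\langle f\rangle^w_E=w(E)^{-1}\int_Efw$.

**(F4) Lin's estimate** ([Li]; for this form see [CC, Chapter 7] or [ASS, Proposition 3.1]). There is $\varepsilon_0>0$ with the following property. Let $u$ be a bounded solution in a ball $B$ of radius $r$, and let $\tau\ge1$. Outside a set of measure at most $C\tau^{-\varepsilon_0}|B|$, every $Y\in\frac12B$ satisfies

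$$
|u(X)-u(Y)-\nabla u(Y)\cdot(X-Y)|\le\tau r^{-2}|X-Y|^2\operatorname{osc}_Bu\qquad\text{for all }X\in B.
$$

**(F5) Gehring's lemma for doubling measures** (see [Z]). Suppose $G\ge0$ satisfies $(\langle G^2\rangle_B^w)^{1/2}\lesssim\langle G\rangle^w_{16B}$ whenever $16B\subset 2B_0$. Then, for some $p_0>2$ depending only on the constants,

$$
(\langle G^{p_0}\rangle^w_{B_0})^{1/p_0}\lesssim(\langle G^2\rangle^w_{2B_0})^{1/2}.
$$

**(F6) Dorronsoro's theorem** [Do]. For a dyadic cube $Q\subset\mathbb R^n$, let $\psi_Q$ be the best affine approximation to $\psi$ in $L^2(3Q)$. Put $\beta(Q)=\ell(Q)^{-1}\langle|\psi-\psi_Q|^2\rangle_{3Q}^{1/2}$. Then

$$
\sum_{Q\subset R}\beta(Q)^2|Q|\lesssim|R|\qquad\text{for every cube }R.
$$

Also $|\nabla\psi_Q|\le C_nK$, and $|\psi-\psi_Q|\le C_nK\ell(Q)$ on $3Q$.

The next lemma is standard. We include the proof because $\Omega$ is unbounded.

**Lemma 2.1.** *Let $Q$ be a cube and $F$ a Borel set.*

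*(a) If $Q'\in\mathcal D_1(Q)$, then $\omega^{X_Q}(Q')\gtrsim1$.*

*(b) If $F\subset Q$ and $X\in\Omega\setminus T(2Q)$, then $\omega^X(F)\approx\omega^{X_Q}(F)\,\omega^X(Q)$.*

*(c) If $F\cap2Q=\emptyset$ and $X\in T(Q)$, then $\omega^X(F)\lesssim(\delta(X)/\ell(Q))^\kappa\omega^{X_Q}(F)$.*

*Proof.* By (F1), $1-\omega^X(Q')\le1/2$ at height $c\ell(Q)$ above the centre of $Q'$. Harnack's inequality gives (a).

Apply (F2) to cubes of side $\ell(Q)/4$ centred on $\partial(2Q)$. With Harnack's inequality and (a), this gives (b) on $\Omega\cap\partial T(2Q)$. The maximum principle extends it to $\Omega\setminus T(2Q)$.

For (c), use (F2) to compare $\omega^X(F)$ with $\omega^X(\mathbb R^n\setminus2Q)$. The latter is $\gtrsim1$ at $X_Q$, by (a) and Harnack's inequality. It has the required decay by (F1). ∎

**Rough coefficients.** Suppose smooth matrices $A_j$ satisfying (1.1) converge to $A$ almost everywhere. For fixed bounded continuous data, the solutions $u_j$ are locally equicontinuous on $\overline\Omega$ by (F1). The measures $\omega_j^X$ are tight by Lemma 2.1(c). So a subsequence converges weakly for every $X$, and the limits attain continuous boundary values.

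If $u\in W^{2,N}_{\rm loc}(\Omega)\cap C(\overline\Omega)$ is a bounded solution of $Lu=0$ with the same data, then $u_j\to u$. To see this, solve $L_jv_j=0$ in $D=\{|x|<r,\ \varepsilon<\delta<r\}$ with $v_j=u$ on $\partial D$. The Alexandrov maximum principle gives

$$
\|v_j-u\|_{L^\infty(D)}\le C_D\|(A_j-A):D^2u\|_{L^N(D)}\to0.
$$

At a fixed point, (F1) makes $|v_j-u_j|$ small uniformly in $j$, if we first take $r$ large and then $\varepsilon$ small.

For continuous $A$, such solutions $u$ exist by mollification and interior $W^{2,N}$ estimates. In that case harmonic measure is unique, and the whole sequence $\omega_j^X$ converges to it.

## 3. Weighted interior estimates

**Lemma 3.1.** *If $Lu=0$ in $2B$, where $B$ has radius $r$, then $(\langle|\nabla u|^2\rangle_B^w)^{1/2}\lesssim r^{-1}\operatorname{osc}_{2B}u$.*

*Proof.* Subtract a constant so that $u$ vanishes at the centre of $B$. Let $\phi\in C_c^\infty(2B)$ be a standard cutoff equal to $1$ on $B$. By (F3),

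$$
0=\int M:D^2(\phi^2u^2)=\int 2\phi^2M\nabla u\cdot\nabla u+8\phi u\,M\nabla u\cdot\nabla\phi+u^2M:D^2(\phi^2).
$$

Cauchy's inequality and doubling finish the proof. ∎

**Lemma 3.2 (Poincaré inequality for solutions).** *If $u$ is a bounded solution in $8B$, where $B$ has radius $r$, then*

$$
\operatorname{osc}_Bu\lesssim r\langle|\nabla u|\rangle^w_{8B}.
$$

*Proof.* We first show that, for every $\varepsilon\in(0,1)$,

$$
\operatorname{osc}_Bu\le\varepsilon\operatorname{osc}_{5B}u+C_\varepsilon r\langle|\nabla u|\rangle^w_{5B}. \tag{3.1}
$$

Normalize $r=1$ and $\operatorname{osc}_{5B}u=1$. We may assume $u(Y)-u(Z)>\varepsilon$ for some $Y,Z\in B$. By (F1) there is $\rho=\rho(\varepsilon)\in(0,1)$ with $u\ge u(Y)-\varepsilon/4$ on $B(Y,\rho)$. Let

$$
\Phi(X)=\frac\varepsilon4\Big(\frac{|X-Y|}2\Big)^{2j},
$$

where the integer $j=j(\varepsilon)$ is so large that $\Phi\ge3$ on $\partial B(Y,3)$. Choose $\eta=\eta(\varepsilon)\in(0,\varepsilon/24]$ so that $|\nabla\Phi|\ge2\eta$ outside $B(Y,\rho)$.

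For $|\xi|\le\eta$, consider $u+\Phi-\xi\cdot(X-Y)$ on $\overline B(Y,3)\subset5B$. Its value at $Z$ is less than $u(Y)-5\varepsilon/8$. On $B(Y,\rho)\cup\partial B(Y,3)$ it is at least $u(Y)-3\varepsilon/8$. Its minimum is therefore attained at an interior point outside $B(Y,\rho)$. Hence $\nabla(u+\Phi)$ maps the set

$$
E=\{\rho\le|X-Y|\le3,\quad|\nabla(u+\Phi)|\le\eta,\quad D^2(u+\Phi)\ge0\}
$$

onto $\overline B(0,\eta)$.

On $E$ we have $A:D^2(u+\Phi)=L\Phi\le C_\varepsilon$, so $0\le\det D^2(u+\Phi)\le C_\varepsilon$. The area formula gives $|E|\ge c_\varepsilon$. Since $|\nabla u|\ge\eta$ on $E$, (2.1) yields $\langle|\nabla u|\rangle^w_{5B}\ge c_\varepsilon$. This proves (3.1).

To remove the first term on the right, keep $r=1$ and set

$$
\Theta=\sup\{r(B')^{N/\theta}\operatorname{osc}_{B'}u:\ 8B'\subset8B\}<\infty,
$$

where $r(B')$ is the radius of $B'$. If $B'$ is admissible, so is every ball of radius $r(B')/4$ centred in $5B'$. Chaining boundedly many of these along a segment gives $r(B')^{N/\theta}\operatorname{osc}_{5B'}u\lesssim\Theta$. By (2.1),

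$$
r(B')^{N/\theta}\langle|\nabla u|\rangle^w_{5B'}\lesssim\langle|\nabla u|\rangle^w_{8B}.
$$

Thus (3.1) gives $\Theta\le C\varepsilon\Theta+C_\varepsilon\langle|\nabla u|\rangle^w_{8B}$. Take $\varepsilon$ small and absorb. ∎

The two lemmas give the hypothesis of (F5) for $G=|\nabla u|$. So there is $p_0>2$ such that solutions in $4B$ satisfy

$$
(\langle|\nabla u|^{p_0}\rangle^w_B)^{1/p_0}\lesssim r^{-1}\operatorname{osc}_{4B}u. \tag{3.2}
$$

For a cube $J_0\subset\mathbb R^N$, let $B(J_0)$ be the concentric ball of radius $40\operatorname{diam}J_0$. For numbers $c(J)$ indexed by cubes, put

$$
\|c\|_{k,J_0}=\Big(\frac1{w(J_0)}\sum_{J\in\mathcal D_k(J_0)}c(J)^2w(J)\Big)^{1/2}.
$$

We measure the distance of a function from affine functions by

$$
b(f,J)=\ell(J)^{-1}\inf_{P\text{ affine}}\|f-P\|_{L^\infty(J)}.
$$

**Proposition 3.3.** *There is $\sigma\in(0,1)$ with the following property. Let $\ell(J_0)=1$, and let $u$ be a solution in $B(J_0)$ with $|u|\le1$. Put $o=\operatorname{osc}_{B(J_0)}u$ and $V=u^2-u(X_0)^2$, where $X_0$ is the centre of $J_0$. If $\|\phi\|_{C^2(J_0)}\lesssim1$, then*

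$$
\big\|b(\phi V,J)+\operatorname{osc}_J(\phi V)\big\|_{k,J_0}\lesssim2^{-\sigma k}o\qquad(k\ge0).
$$

*Proof.* Let $s(J)=\ell(J)^{-1}\operatorname{osc}_Ju$. Apply Lemma 3.2 to the ball of radius $\operatorname{diam}J$ concentric with each $J\in\mathcal D_k(J_0)$. Jensen's inequality, bounded overlap and (3.2) give

$$
\sum_{J\in\mathcal D_k(J_0)}s(J)^{p_0}w(J)\lesssim o^{p_0}w(J_0). \tag{3.3}
$$

Use (F4) in $B(J_0)$ with $\tau=2^{k/2}$. Call $J\in\mathcal D_k(J_0)$ bad if it is contained in the exceptional set. If $J$ is not bad, then $b(u,J)\lesssim2^{-k/2}o$. By (2.1), the bad cubes have total weight at most $C2^{-k\theta\varepsilon_0/2}w(J_0)$. On them use $b(u,J)\le s(J)$, Hölder's inequality and (3.3). We obtain

$$
\|b(u,\cdot)\|_{k,J_0}\lesssim\Big(2^{-k/2}+2^{-\frac{k\theta\varepsilon_0}2\left(\frac12-\frac1{p_0}\right)}\Big)o. \tag{3.4}
$$

Expanding a product about a point of $J$ shows that

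$$
b(f_1f_2,J)\le\|f_1\|_{L^\infty(J)}b(f_2,J)+\|f_2\|_{L^\infty(J)}b(f_1,J)+\frac{\operatorname{osc}_Jf_1\ \operatorname{osc}_Jf_2}{\ell(J)}.
$$

Apply this to $u\cdot u$ and then to $\phi\cdot V$. Since $|V|\le2o$, and $\operatorname{osc}_Ju\lesssim2^{-\kappa k}$ by (F1), we get

$$
b(\phi V,J)\lesssim b(u,J)+2^{-\kappa k}s(J)+2^{-k}o.
$$

Also $\operatorname{osc}_J(\phi V)\lesssim2^{-k}(s(J)+o)$. Now use (3.3) and (3.4). ∎

## 4. Oscillation of the matrix $M$

For cubes in $\mathbb R^N$ define

$$
a(J)=\max_{J'\in\mathcal D_1(J)}\frac{|\langle M\rangle_{J'}-\langle M\rangle_J|}{\langle w\rangle_J},\qquad
\alpha(J_0)=\sum_{k\ge0}2^{-\sigma k}\|a\|_{k,J_0}.
$$

Both quantities are bounded, since $|M|\lesssim w$.

**Lemma 4.1.** *Let $J_0$ have side $\ell$, and let $u,o,V$ be as in Proposition 3.3. Suppose $|D^j\phi|\lesssim\ell^{-j}$ on $J_0$ for $j=0,1,2$. If $F=\phi V$ or $F=\ell\phi\,\partial_iV$, then*

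$$
\Big|\int_{J_0}(M-\langle M\rangle_{J_0})F\Big|\lesssim\alpha(J_0)\,o\,w(J_0).
$$

*For $F=\phi$ the same estimate holds without the factor $o$.*

*Proof.* Rescale to $\ell=1$. Orthogonality of martingale differences in $L^2(J_0,dX)$ gives

$$
\Big|\int_{J_0}(M-\langle M\rangle_{J_0})F\Big|\le\sum_{J\in\mathcal D(J_0)}a(J)\,d_F(J)\,w(J),
$$

where $d_F(J)=\max_{J'\in\mathcal D_1(J)}|\langle F\rangle_{J'}-\langle F\rangle_J|$. The right side is at most

$$
w(J_0)\sum_k\|a\|_{k,J_0}\|d_F\|_{k,J_0}.
$$

We always have $d_F(J)\le\operatorname{osc}_JF$. This settles $F=\phi$ and, by Proposition 3.3, $F=\phi V$. Both cases use only the $C^1$ norm of $\phi$.

Next, $d_{\partial_if}(J)\lesssim b(f,J)$. Indeed, subtracting an affine function from $f$ does not change the left side, and $|\langle\partial_if\rangle_{J'}|\le2\|f\|_{L^\infty(J')}/\ell(J')$ for any cube $J'$. Proposition 3.3 therefore settles $F=\partial_i(\phi V)$. Finally, $\phi\,\partial_iV=\partial_i(\phi V)-(\partial_i\phi)V$. ∎

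**Lemma 4.2.** *For every dyadic cube $I_0\subset\mathbb R^N$,*

$$
\sum_{I\in\mathcal D(I_0)}\alpha(3I)^2|I|\lesssim|I_0|.
$$

*Proof. Step 1.* For every cube $J_0$,

$$
\sum_{J\in\mathcal D(J_0)}a(J)^2w(J)\lesssim w(J_0). \tag{4.1}
$$

This is a form of Buckley's inequality [Bu]. To prove it, let $v=M\xi\cdot\xi$ with $|\xi|=1$, so that $v\approx w$. The function $\varphi(y)=y\log y$ has $\varphi''(y)=1/y$. Also $\langle v\rangle_{J'}\le2^N\langle v\rangle_J$ for each child $J'$ of $J$. Taylor's formula gives

$$
\sum_{J'\in\mathcal D_1(J)}\frac{|\langle v\rangle_{J'}-\langle v\rangle_J|^2}{\langle v\rangle_J}|J'|
\lesssim\sum_{J'\in\mathcal D_1(J)}\varphi(\langle v\rangle_{J'})|J'|-\varphi(\langle v\rangle_J)|J|.
$$

Summed over $J\in\mathcal D(J_0)$, the right side telescopes to at most $\int_{J_0}v\log(v/\langle v\rangle_{J_0})$. This is $\lesssim w(J_0)$ by the reverse Hölder inequality in (F3). Polarization gives (4.1).

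*Step 2.* The triples of dyadic intervals are exactly the intervals $2^i[j,j+3)$ with $i,j\in\mathbb Z$. Every integer is uniquely of the form $2j$ or $2j+3$. It follows, in any dimension, that the children of a triple are triples, and that each triple is a child of exactly one triple.

For fixed $k$, the families $\mathcal D_k(3I)$, $I\in\mathcal D(I_0)$, therefore have no common members. They are contained in the union of the families $\mathcal D(3I_1)$, where $I_1$ ranges over the $3^N$ dyadic cubes of side $\ell(I_0)$ in $3I_0$. By Cauchy–Schwarz, (4.1) and doubling,

$$
\sum_{I\in\mathcal D(I_0)}\alpha(3I)^2w(I)\lesssim\sum_k2^{-\sigma k}\sum_{I\in\mathcal D(I_0)}\ \sum_{J\in\mathcal D_k(3I)}a(J)^2w(J)\lesssim w(I_0). \tag{4.2}
$$

*Step 3.* Let $G=\sum_{I\in\mathcal D(I_0)}\alpha(3I)^2\mathbf 1_I$. Expand $G^j$ over nested chains of cubes and apply (4.2) $j$ times. This gives $\int G^jw\le j!\,C^jw(I_0)$. By Chebyshev's inequality and (2.1),

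$$
|\{G>y\}|\le C_jy^{-j\theta}|I_0|.
$$

Choose $j>1/\theta$ and integrate over $y\ge1$. ∎

## 5. The Carleson measure estimate

Let $\mathcal W=\mathcal W(\Omega)$ be the family of maximal dyadic cubes $I\subset\mathbb R^N$ with $\Lambda I\subset\Omega$, where $\Lambda=\Lambda(n,K)$ is large. These cubes partition $\Omega$. Write $\ell_I=\ell(I)$ and $B_I=B(3I)$, and let $Q_I\subset\mathbb R^n$ be the projection of $I$. Put

$$
\rho_I(x,t)=t-\psi_{Q_I}(x).
$$

We fix $\Lambda\ge100$ so large that

$$
\Lambda\ell_I/4\le\delta\lesssim\ell_I\ \text{ on }8B_I,\qquad \rho_I\approx\ell_I\ \text{ on }3I. \tag{5.1}
$$

The second requirement can be met because $|\rho_I-\delta|\le C_nK\ell_I$ on $3I$.

By (5.1), intersecting balls $8B_I$ have comparable radii, and these balls have bounded overlap. Also, each dyadic cube of $\mathbb R^n$ equals $Q_I$ for only boundedly many $I\in\mathcal W$.

**Proposition 5.1.** *There is $C_1=C_1(n,K)$ with the following property. For a cube $R\subset\mathbb R^n$, set*

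$$
\mathcal A(\Omega,R)=1+\frac1{|R|}\sum_{I\in\mathcal W,\ Q_I\subset C_1R}\alpha(3I)^2\ell_I^n.
$$

*Every solution in $\Omega$ with $|u|\le1$ satisfies*

$$
\sum_{I\in\mathcal W,\ Q_I\subset R}(\operatorname{osc}_{B_I}u)^2\ell_I^n\lesssim\mathcal A(\Omega,R)|R|.
$$

*Proof.* Take a smooth nonnegative partition of unity $\{\chi_I\}$ on $\Omega$, with $\chi_I$ supported in $2I$ and $|D^j\chi_I|\le C_j\ell_I^{-j}$. Write $I'\sim I$ if $2I'\cap2I\ne\emptyset$. Put

$$
M_I=\langle M\rangle_{3I},\qquad w_I=\langle w\rangle_{3I},\qquad
\gamma_I=\sum_{I'\sim I}\big(\alpha(3I')+\beta(Q_{I'})\big)\lesssim1.
$$

The constant matrix $M_I/w_I$ satisfies (1.1).

**Step 1: a test function and a divergence-free field.** Let $\xi_I=\nabla\rho_I$, so that $\xi_I\cdot e_N=1$ and $|\xi_I|\approx1$. Define

$$
g_I=\frac{\rho_I}{M_I\xi_I\cdot\xi_I},\qquad Z_I=M_I\nabla g_I-e_N,\qquad S_I=\rho_I\,(Z_I\otimes e_N-e_N\otimes Z_I).
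$$

The vector $Z_I$ is constant and bounded, and $Z_I\cdot\xi_I=0$. Hence $\operatorname{div}S_I=Z_I$, that is,

$$
M_I\nabla g_I=e_N+\operatorname{div}S_I. \tag{5.2}
$$

If $I'\sim I$, then $3I\cap3I'$ contains a cube of side comparable to $\ell_I$, and $w_{I'}\approx w_I$. Apply Lemma 4.1 on $3I$ and on $3I'$ to a bump function supported in that cube. This gives

$$
|M_I-M_{I'}|\lesssim\gamma_Iw_I.
$$

Comparing $\psi_{Q_I}$ and $\psi_{Q_{I'}}$ with $\psi$ on the projection of the same cube gives

$$
|\rho_I-\rho_{I'}|+\ell_I|\xi_I-\xi_{I'}|\lesssim\gamma_I\ell_I\quad\text{on }3I.
$$

Consequently the affine functions $w_I(g_I-g_{I'})$ and $S_I-S_{I'}$ are $O(\gamma_I\ell_I)$ on $3I$.

Set $g=\sum\chi_Ig_I$ and $S=\sum\chi_IS_I$. On $2I$ we have $g-g_I=\sum_{I'\sim I}\chi_{I'}(g_{I'}-g_I)$, and likewise for $S$. So on $2I$, for $0\le j\le4$,

$$
w_I|D^j(g-g_I)|+|D^j(S-S_I)|\lesssim\gamma_I\ell_I^{1-j},\qquad w_I|D^jg|\lesssim\ell_I^{1-j}. \tag{5.3}
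$$

By (5.1) and doubling, $g\approx\ell_I/w_I$ on $8B_I$.

The field $H=e_N+\operatorname{div}S$ is smooth and bounded in $\Omega$. It is divergence-free because $S$ is antisymmetric. By (5.2) and (5.3), on $2I$,

$$
M\nabla g=H+(M-M_I)\nabla g+G_I,\qquad |G_I|+\ell_I|\nabla G_I|\lesssim\gamma_I, \tag{5.4}
$$

where $G_I=M_I\nabla(g-g_I)-\operatorname{div}(S-S_I)$. This splitting takes the place of the Hodge decomposition in [HLM]. The matrix $S$ encodes the tangential integration by parts of Kenig and Pipher [KP].

**Step 2: the cutoff.** For $0<\varepsilon<\ell(R)$, consider the finite family

$$
\mathcal F=\{I\in\mathcal W:Q_I\subset R,\ \ell_I\ge\varepsilon\},
$$

and put $\zeta=\sum_{I\in\mathcal F}\chi_I$. Let $\mathcal F_\partial$ consist of those $I\in\mathcal F$ for which $\zeta\not\equiv1$ on $8B_I$.

For such an $I$, the ball $8B_I$ meets $2I'$ for some $I'\in\mathcal W\setminus\mathcal F$. So either $\ell_I\approx\varepsilon$ or $\operatorname{dist}(Q_I,\partial R)\lesssim\ell_I$. The first case involves boundedly many generations. In the second, cubes of side $\ell$ contribute at most $C\ell\,\ell(R)^{n-1}$ to $\sum\ell_I^n$. Therefore

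$$
\sum_{I\in\mathcal F_\partial}\ell_I^n\lesssim|R|. \tag{5.5}
$$

Moreover, $|\nabla\zeta|\lesssim\sum_{I\in\mathcal F_\partial}\ell_I^{-1}\mathbf 1_{2I}$.

**Step 3: integration by parts.** Put $U=u^2$ and $o_I=\operatorname{osc}_{B_I}u$. Let $V_I$ be $U$ minus its value at the centre of $I$. Define

$$
\mathcal E=\int\zeta g\,M\nabla u\cdot\nabla u.
$$

Since $M:D^2U=2M\nabla u\cdot\nabla u$, identity (1.4) gives

$$
-2\mathcal E=\int g\,M\nabla\zeta\cdot\nabla U+\int\zeta g\,\operatorname{div}M\cdot\nabla U+\int\zeta\,M\nabla g\cdot\nabla U=:T_1+T_2+T_3.
$$

By Lemma 3.1 and (5.5),

$$
|T_1|\lesssim\sum_{I\in\mathcal F_\partial}w_I^{-1}\int_{2I}|\nabla u|\,w\lesssim\sum_{I\in\mathcal F_\partial}\ell_I^n\lesssim|R|.
$$

For $T_2$, write $\zeta g=\sum_{I\in\mathcal F}\phi_I$ with $\phi_I=\chi_Ig$. The field $\operatorname{div}M=\operatorname{div}(M-M_I)$ is divergence-free, so

$$
\begin{aligned}
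\int\phi_I\operatorname{div}M\cdot\nabla V_I
&=-\int V_I\operatorname{div}(M-M_I)\cdot\nabla\phi_I\\
&=\int(M-M_I):\big(\nabla\phi_I\otimes\nabla V_I+V_ID^2\phi_I\big).
\end{aligned}
$$

Apply Lemma 4.1 on $3I$, taking for $\phi$ the entries of $w_I\nabla\phi_I$ and of $w_I\ell_ID^2\phi_I$. These are admissible by (5.3). The last integral is then bounded in absolute value by

$$
C(w_I\ell_I)^{-1}\alpha(3I)\,o_I\,w(3I)\lesssim\gamma_Io_I\ell_I^n.
$$

For $T_3$, use (5.4) and $\operatorname{div}H=0$ to write

$$
T_3=-\int U\,H\cdot\nabla\zeta+\sum_{I\in\mathcal F}\int\chi_I(M-M_I)\nabla g\cdot\nabla V_I-\sum_{I\in\mathcal F}\int V_I\operatorname{div}(\chi_IG_I).
$$

The first integral is $O(|R|)$ by (5.5). Each term of the first sum is $O(\gamma_Io_I\ell_I^n)$ by Lemma 4.1. Each term of the second sum obeys the same bound, by (5.4) and $|V_I|\le2o_I$. Altogether,

$$
\mathcal E\lesssim|R|+\sum_{I\in\mathcal F}\gamma_Io_I\ell_I^n. \tag{5.6}
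$$

**Step 4: absorption.** If $I\in\mathcal F\setminus\mathcal F_\partial$, Lemma 3.2 gives

$$
o_I^2\ell_I^n\lesssim\frac{\ell_I}{w_I}\int_{8B_I}|\nabla u|^2w\lesssim\int_{8B_I}\zeta g\,M\nabla u\cdot\nabla u.
$$

On $\mathcal F_\partial$ use $o_I\le2$ and (5.5). By bounded overlap, $\sum_{\mathcal F}o_I^2\ell_I^n\lesssim|R|+\mathcal E$. The sums are finite, so (5.6) and Cauchy's inequality yield

$$
\sum_{I\in\mathcal F}o_I^2\ell_I^n\lesssim|R|+\sum_{I\in\mathcal F}\gamma_I^2\ell_I^n.
$$

Choose $C_1$ so that $Q_{I'}\subset C_1R$ whenever $I'\sim I\in\mathcal F$. By (F6), the right side is $\lesssim\mathcal A(\Omega,R)|R|$. Let $\varepsilon\to0$. ∎

## 6. From the Carleson estimate to harmonic measure

The nested sets below are a version of the good $\varepsilon$-covers of [KKPT, KKiPT, HLM]. Testing a Carleson estimate on randomly signed sums is an idea used in [GMT].

**Proposition 6.1.** *For every cube $R$ and every Borel set $E\subset R$ with $|E|>0$,*

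$$
\omega^{X_R}(E)\ge\exp\big(-C\mathcal A(\Omega,3R)\,|R|/|E|\big).
$$

*Proof.* Write $\omega=\omega^{X_R}$. By outer regularity we may assume that $E$ is relatively open in $R$. By Lemma 2.1, $\omega(R)\gtrsim1$, and there is a constant $D$ with $\omega(Q)\le D\omega(Q')$ whenever $Q'$ is a child of $Q\in\mathcal D(R)$. In particular $\omega(E)>0$.

Put $\tau=2D$, and let $k\ge0$ be the largest integer with $\omega(E)\le\tau^{-k}\omega(R)$. Then $\log(1/\omega(E))\lesssim k+1$. Since $\mathcal A\ge1$, it suffices to prove

$$
k|E|\lesssim\mathcal A(\Omega,3R)|R|. \tag{6.1}
$$

For $1\le j\le k$, let $\mathcal S_j$ be the family of maximal $Q\in\mathcal D(R)$ with $\omega(E\cap Q)>\tau^{-j}\omega(Q)$. Let $O_j$ be its union, and put $O_0=E$. Because $E$ is relatively open, $O_0\subset O_1\subset\dots\subset O_k$. The cube $R$ is never selected, so maximality gives

$$
\tau^{-j}<\frac{\omega(E\cap Q)}{\omega(Q)}\le D\tau^{-j}\qquad(Q\in\mathcal S_j).
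$$

In particular, no cube belongs to two of the families.

Let $Q\in\mathcal S_j$. If $j\ge2$, every cube of $\mathcal S_{j-1}$ that meets $Q$ is contained in $Q$. Hence, for all $j\ge1$,

$$
\omega(Q\cap O_{j-1})\le\tau^{j-1}\omega(Q\cap E)\le\tfrac12\omega(Q).
$$

Thus the sets $F_Q=Q\setminus O_{j-1}$, for $Q\in\mathcal S_j$ and $1\le j\le k$, are pairwise disjoint, and $\omega(F_Q)\ge\omega(Q)/2$.

Let $u_Q(X)=\omega^X(F_Q)$. By Lemma 2.1(b), $u_Q(X_Q)\ge c>0$. By (F1), $u_Q\le c/2$ at height $c'\ell(Q)$ above $\partial(2Q)$, for a small constant $c'$. So $u_Q$ oscillates by at least $c/2$ on the connected set

$$
\{x\in\overline{2Q},\quad c'\ell(Q)\le\delta\le3\ell(Q)\}.
$$

This set meets boundedly many $I\in\mathcal W$. By (5.1), they all satisfy $\ell_I\approx\ell(Q)$ and $Q_I\subset3Q\subset3R$. One of them, denoted $I(Q)$, satisfies $\operatorname{osc}_{B_{I(Q)}}u_Q\gtrsim1$. The map $Q\mapsto I(Q)$ has bounded multiplicity.

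Take a finite subfamily $\mathcal S\subset\bigcup_j\mathcal S_j$ and independent random signs $\epsilon_Q$. Put $u=\sum_{Q\in\mathcal S}\epsilon_Qu_Q$. Since the sets $F_Q$ are disjoint, $|u|\le1$. For any two points $X,Y$,

$$
\mathbb E|u(X)-u(Y)|^2=\sum_{Q\in\mathcal S}|u_Q(X)-u_Q(Y)|^2.
$$

Therefore $\mathbb E(\operatorname{osc}_{B_{I(Q)}}u)^2\gtrsim1$ for each $Q\in\mathcal S$. Proposition 5.1 now gives

$$
\sum_{Q\in\mathcal S}|Q|\lesssim\mathbb E\sum_{I\in\mathcal W,\ Q_I\subset3R}(\operatorname{osc}_{B_I}u)^2\ell_I^n\lesssim\mathcal A(\Omega,3R)|R|.
$$

As $\mathcal S$ exhausts $\bigcup_j\mathcal S_j$, the left side tends to $\sum_{j=1}^k|O_j|\ge k|E|$. This proves (6.1). ∎

## 7. Proofs of the theorems

### Proof of Theorem B

First let $A$ be smooth. We use the same $w$, and hence the same numbers $\alpha(3I)$, for every $h$. By Proposition 6.1, (1.3) holds with $m(h)=C\mathcal A(\Omega_h,3R)$.

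Fix a dyadic cube $I$ with centre $Y$. By (5.1), $I\in\mathcal W(\Omega_h)$ forces $0<\delta(Y)-h\lesssim\ell_I$. So the set of such $h$ is an interval of length $O(\ell_I)$.

All cubes that contribute to $\mathcal A(\Omega_h,3R)$ for $0<h<\ell(R)$ lie in boundedly many dyadic cubes $I_0$ of side comparable to $\ell(R)$. By Lemma 4.2,

$$
\int_0^{\ell(R)}\mathcal A(\Omega_h,3R)\,dh\lesssim\ell(R)+\frac1{|R|}\sum_{I_0}\sum_{I\in\mathcal D(I_0)}\alpha(3I)^2\ell_I^{n+1}\lesssim\ell(R).
$$

For continuous $A$, take mollifications $A_j$ with corresponding functions $m_j$, and put $m=\liminf m_j$. Fatou's lemma gives the integral bound. For compact $E$, weak convergence gives $\omega_h(E)\ge\limsup_j\omega_{j,h}(E)$, and hence (1.3). Inner regularity extends (1.3) to Borel sets.

For the last assertion, apply this with $R=[-j,j)^n$ and with $\psi-j$ in place of $\psi$, for $j=1,2,\dots$. Null sets of harmonic measure do not depend on the pole. ∎

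### Proof of Theorem A

**Smooth coefficients.** If $A=A(x)$, the measure $\omega_h$ in Theorem B does not depend on $h$. Choosing $h$ with $m(h)\le C$, we obtain

$$
\omega^{X_R}(E)\ge\exp(-C|R|/|E|) \tag{7.1}
$$

for every cube $R$ and every Borel set $E\subset R$ with $|E|>0$.

Fix $Q$ and $X\in\Omega\setminus T(2Q)$. Let $\nu$ be the multiple of $\omega^X$ with $\nu(Q)=|Q|$. By (7.1) and Lemma 2.1(b),

$$
E\subset R\in\mathcal D(Q),\quad|E|\ge|R|/2\quad\Longrightarrow\quad\nu(E)\ge c\,\nu(R).
$$

We recall the standard passage to (1.2) [CF]. For $j\ge1$, let $U_j$ be the union of the maximal $R\in\mathcal D(Q)$ with $\nu(R)>2^{Nj}|R|$. Each such $R$ has $\nu(R)\le2^{n+Nj}|R|$, so $|R\cap U_{j+1}|\le|R|/2$. Hence $\nu(U_{j+1})\le(1-c)\nu(U_j)$.

The dyadic maximal function $\nu^*$ of $\nu$ in $Q$ therefore satisfies $\int_Q(\nu^*)^{q-1}d\nu\lesssim|Q|$ for some $q>1$. The generation-$i$ dyadic averages $\nu_i$ of $\nu$ then satisfy

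$$
\int_Q\nu_i^q\,dx=\int_Q\nu_i^{q-1}\,d\nu\lesssim|Q|.
$$

This gives $\omega^X\ll dx$ on $Q$, together with (1.2). Harnack's inequality extends absolute continuity to all of $\mathbb R^n$ and all poles.

**Measurable coefficients.** Let $\omega^X=\lim\omega_j^X$ as in Section 1. By (1.2) and Harnack's inequality, the densities $k_j^X$ are bounded in $L^q_{\rm loc}$. They therefore converge weakly in $L^q_{\rm loc}$ to a density $k^X$ of $\omega^X$.

Estimates (1.2) and (7.1), Harnack's inequality and Lemma 2.1 all pass to the limit. In particular, (7.1) gives $dx\ll\omega^X$.

**The Dirichlet problem.** Suppose $|x-x_0|<\delta(X)$. Let $Q$ be centred at $x_0$ with side $4\delta(X)$. Split $\mathbb R^n$ into $2Q$ and the annuli $2^jQ\setminus2^{j-1}Q$, $j\ge2$. Lemma 2.1(c), Harnack's inequality and (1.2) give

$$
|u(X)|\lesssim\sum_{j\ge1}2^{-j\kappa}\int_{2^jQ}|f|\,d\omega^{X_{2^jQ}}\lesssim\sum_{j\ge1}2^{-j\kappa}\langle|f|^{q'}\rangle_{2^jQ}^{1/q'}. \tag{7.2}
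$$

Thus $N_*u\lesssim(\mathcal M|f|^{q'})^{1/q'}$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. This proves the $L^p$ estimate for $p>q'$. Nontangential convergence holds for $f\in C_c(\mathbb R^n)$, and extends to $L^p$ by density and the maximal estimate.

Finally, (7.2) holds uniformly for the approximating operators. So $u$ is the locally uniform limit of the classical solutions $\int f\,d\omega_j^X$. If $A$ is continuous, $u$ is a strong solution. ∎

## 8. The exponent must depend on the ellipticity

The following is a variant of an example in [KKPT]. In $\{t>0\}$, for $\mu>0$, let

$$
L=\Delta_x+2\mu\operatorname{sgn}(x_1)\,\partial_1\partial_t+(1+\mu^2)\partial_t^2.
$$

Put

$$
\tau=\frac{-\mu+i}{1+\mu^2},\qquad s=\frac\pi{\arg\tau}-1,\qquad v(x,t)=-\operatorname{Im}\,(|x_1|+\tau t)^{-s}.
$$

Since $1+2\mu\tau+(1+\mu^2)\tau^2=0$, we have $Lv=0$ where $x_1\ne0$. Since $(s+1)\arg\tau=\pi$, both one-sided derivatives $\partial_1v$ vanish on $\{x_1=0\}$. So $v$ is a positive $C^{1,1}_{\rm loc}$ solution.

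The bounded strong solutions $v(x,t+\varepsilon)$ are represented by harmonic measure, by Section 2. Their boundary values are $f_\varepsilon=\varepsilon^{-s}f_1(x_1/\varepsilon)$, where $|f_1(y)|\le C_\mu(1+|y|)^{-1-s}$.

Suppose (1.2) held with $q'<1/s$. Then

$$
\int_{\mathbb R}f_\varepsilon^{q'}\,dx_1=C\varepsilon^{1-sq'}\to0\qquad(\varepsilon\to0),
$$

and (7.2) would force $v=0$. Hence $q'\ge1/s$. Since $s\to0$ as $\mu\to\infty$, no single $q>1$ works for all ellipticity constants.
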